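\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\M{\mathbf{M}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\fh{\mathfrak{h}}
\def\fk{\mathfrak{k}}
\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}
\def\fD{\mathfrak{D}}
\def\p{\partial}
\def\ls{\lesssim}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Global regularity of the quasineutral gyrokinetic equation]
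{Gyrokinetics at zero Debye length: on the global regularity of the
collisional electromagnetic equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nonlinear electromagnetic gyrokinetic equation in a
three-dimensional periodic box, for one kinetic species in a Boltzmann
background. The gyroaverages are exact, the plasma is quasineutral, and
collisions are described by the gyroaveraged Dougherty operator. For every
positive collision frequency, we prove that smooth rapidly decaying data of
any size give rise to a unique global smooth solution. The proof combines a
velocity averaging lemma with a Van Kampen transform.
\vspace{0.3cm}\\
\noindent\emph{Keywords:} gyrokinetic equation; quasineutrality; regularity;
averaging lemmas
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The gyrokinetic equation of Frieman and Chen \cite{FC} is the standard model
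for turbulence in a strongly magnetized plasma, in fusion as well as in
astrophysics \cite{Howes,Sch}. In most applications the Debye length is
negligible, and the Poisson equation is replaced by the quasineutrality
condition. The electric potential then has no elliptic regularity. It gains
half a derivative across the magnetic field from the gyroaverage, and nothing
along the field. In this article, we show that solutions nevertheless remain
smooth for all time in the presence of collisions, however weak.

Let $x\in\T^2$ and $z\in\T$ be the coordinates across and along the magnetic
field; the periods are arbitrary. The velocity is $\xi=(v,w)\in\R\times\R^2$.
We write $r=|w|$ and
\[
M(\xi)=(2\pi)^{-3/4}e^{-|\xi|^2/4},
\]
so that $M^2$ is the Maxwellian. The frequency dual to $x$ is $k$, and
functions of $k$ act as Fourier multipliers. The fields
$\Phi=(\phi,A_\parallel,B_\parallel)$ define a potential and a drift,
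\begin{equation}\label{eq:chi}
\chi=J_0(|k|r)(\phi-vA_\parallel)+r^2\frac{J_1(|k|r)}{|k|r}B_\parallel,
\qquad u=\nabla_x^\perp\chi,
\end{equation}
where $J_0,J_1$ are Bessel functions. The equation for the perturbed
distribution $g$ and its non-adiabatic part $h=g+M^2\chi$ reads
\begin{equation}\label{eq:GK}
\p_tg+v\p_zh+u\cdot\nabla_xh+\omega\p_{x_2}h+\omega_*M^2\p_{x_2}\chi
=\nu\,\mathcal Ch .
\end{equation}
Here $\omega=\kappa_B(v^2+r^2/2)$ is the magnetic drift, and
$\omega_*=\kappa_n+\kappa_T(|\xi|^2-3)/2$ is the drive by the background
gradients. As usual, the fields have zero mean in $x$. For $k\neq0$ they are
determined by quasineutrality and Amp\`ere's law,
\begin{equation}\label{eq:fields}
\begin{gathered}
(1+\tau)\phi=\int J_0(|k|r)h\,d\xi,\qquad
\frac{2|k|^2}{\beta}A_\parallel=\int vJ_0(|k|r)h\,d\xi,\\
\frac2\beta B_\parallel=-\int r^2\frac{J_1(|k|r)}{|k|r}h\,d\xi .
\end{gathered}
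\end{equation}
The term $\tau\phi$ is the Boltzmann response of the second species. The
gyroaveraged Dougherty operator \cite[Section 3.5]{MDL} is
\[
\mathcal Ch=\dv_\xi(\nabla_\xi h+\xi h)+\Delta_xh
+M^2\sum_{j=1}^3c_j\int c_jh\,d\xi ,
\]
with $c_1=vJ_0(|k|r)$, $c_2=rJ_1(|k|r)$ and
$c_3=(|\xi|^2-3)J_0(|k|r)/\sqrt3$.

Regarding the mathematical theory, finite Larmor radius models were derived by
Fr\'enod and Sonnendr\"ucker \cite{FS} and by Ghendrih, Hauray and Nouri
\cite{GHN}. The work closest to ours is that of Hauray and Nouri \cite{HN}.
They point out that well-posedness of quasineutral gyrokinetic models is
unknown. They then study an electrostatic model with collisions in which the
parallel direction is suppressed, and obtain global weak solutions and
short-time uniqueness. Giorgi and Hauray \cite{GH} prove well-posedness for a
two-dimensional model whose Debye length is comparable to the Larmor radius.
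We know of no global regularity result for large data under quasineutrality in
three dimensions, even in the electrostatic case.

\begin{defi}
Let $\mathscr S$ be the space of smooth functions on $\T^2\times\T\times\R^3$
which decay rapidly in $\xi$ together with all their derivatives. A solution
of \eqref{eq:chi}--\eqref{eq:fields} is called smooth on a time interval $I$
if $g/M\in C^\infty(I;\mathscr S)$.
\end{defi}

Our result is the following.

\begin{thm}\label{thm}
Let $\nu,\tau,\beta>0$ and $\kappa_B,\kappa_n,\kappa_T\in\R$. For every real
$g_0$ with $g_0/M\in\mathscr S$, the system
\eqref{eq:chi}--\eqref{eq:fields} has a unique smooth solution on
$[0,\infty)$ with $g(0)=g_0$.
\end{thm}

Let us explain the obstacles and outline the proof. The free energy bounds
$f=g/M$ in $L^2$. It does not prevent the energy from concentrating near a
plane $z=\mathrm{const}$, where the drift would then overwhelm the collisions.
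Since $u$ is divergence free, one would like to propagate $L^p$ norms. This is
prevented by the term $v\p_z\chi$, which loses a derivative.

We remove this term by a transform in $v$ of the type introduced by Van Kampen
and Case \cite{VK,Case}. Its use in collisional gyrokinetics was proposed by
Heninger and Morrison \cite{HM}. The transform does not commute with the
drift, and the commutator acts as a potential of size $b^2$, where
\[
b(t,z)=\|\Phi(t,\cdot,z)\|_{H^{1/2}(\T^2)} .
\]
We measure this potential along the parallel motion of a colliding particle,
as in the theory of Kato classes \cite{AS}.

\begin{defi}\label{def:kato}
The Kolmogorov process is given by $dZ_t=V_t\,dt$ and
$dV_t=\sqrt{2\nu}\,dW_t$, where $W$ is a Brownian motion. For $I=[t_0,t_1]$
and $a=a(t,z)\ge0$, we set
\[
\fk_I(a)=\sup\,\E\int_{t'}^{t_1}a(t,Z_t)\,dt,\qquad
[a]_{s,I}=\fk_I(a^s)^{1/s}.
\]
The supremum is over all starting times $t'\in I$ and all starting points.
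\end{defi}

Counting the crossings of two trajectories, an idea which goes back to Bony
\cite{Bony}, only reaches exponents $s<2$. The main step is to pass this
threshold.

\begin{lem}\label{lem:main}
Suppose a solution is smooth on $[0,T)$ with $T<\infty$. Then there are
$s_1>2$ and $\ell,C>0$ such that $[b]_{s_1,J}\le C$ for all compact intervals
$J\subset[0,T)$ of length at most $\ell/2$.
\end{lem}

To prove it, we split the solution into its responses to the fields of
perpendicular frequency $K$. A velocity average gains half a derivative
\cite{GPS,GLPS}. We apply this fact twice, to the solution and to the
response, and so recover the whole derivative in $v\p_z\chi$. By treating
small and large Larmor radii separately, we also gain a negative power of $K$.
This power is then exchanged for integrability. Once Lemma~\ref{lem:main} is
available, $L^p$ bounds and smoothness follow.

Section~\ref{sec:GK} fixes the notation, and Section~\ref{sec:gyro} collects
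estimates for the gyroaverage. Section~\ref{sec:local} contains the local
theory. The transform is constructed in Section~\ref{sec:transform}, and the
Kolmogorov equation is studied in Section~\ref{sec:kolm}. We prove the
averaging lemma in Section~\ref{sec:avg}, Lemma~\ref{lem:main} in
Section~\ref{sec:field}, and Theorem~\ref{thm} in Section~\ref{sec:reg}.

\section{Gyrokinetic equation}\label{sec:GK}

Let $\fh=L^2(\T^2_x\times\R^2_w)$, with norm $|\cdot|$, and let
$\Lambda=(1-\Delta_x)^{1/2}$. For a function $y(t,x,z,\xi)$, possibly complex,
$|y|$ is thus a function of $(t,z,v)$. We also use the functions of $(t,z)$
\[
\|y\|^2=\int|y|^2\,dv,\qquad
\|y\|_1^2=\|\nabla_{x,\xi}y\|^2+\tfrac14\|\xi y\|^2\ge\|\Lambda y\|^2,
\]
and the norm $\|\cdot\|_{-1}$ dual to $\|\cdot\|_1$. Norms such as
$\|y\|_{L^2_tL^p_z}$ are norms of $\|y\|$, while $\|y\|_{L^p_v}$ and
$\|y\|_{L^p_{z,v}}$ are norms of $|y|$. The energy norm on an interval $I$ is
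\[
\cE_I(y)^2=\sup_I\int\|y\|^2\,dz+\int_I\!\int\|y\|_1^2\,dzdt .
\]
For dyadic $K\ge2$, $P_K$ is the projection onto $K\le|k|<2K$, and $P_1$ is
the projection onto $|k|<2$.

We write $M\chi=\M(v)\Phi$. Then $\M(v)=e^{-v^2/4}(\M_0+v\M_1)$, where
$\M_0,\M_1$ map $L^2(\T^2)^3$ to $\fh$. In terms of $f=g/M$, the equations
\eqref{eq:fields} become
\[
\int\M^*(f+\M\Phi)\,dv=D\Phi,\qquad
D=\diag\bigl(1+\tau,-2|k|^2/\beta,-2/\beta\bigr).
\]
Let $\Gamma(k)$ be the $3\times3$ matrix $\int\M^*\M\,dv$. By the decay of the
Bessel functions, $\Gamma=O(|k|^{-1})$.

\begin{prop}\label{prop:P}
The matrix $\alpha=(D-\Gamma)^{-1}$ exists and is bounded uniformly in
$k\ne0$. Put $\alpha(0)=0$ and
\[
\Phi[y]=\alpha\int\M^*y\,dv,\qquad Py=\M\Phi[y].
\]
Then $1+P$ is self-adjoint on $L^2(\R;\fh)$, and $c\le1+P\le C$ for some
$c,C>0$.
\end{prop}

\begin{proof}
Fix $k\ne0$ and let $Qy=\M D^{-1}\int\M^*y\,dv$. This operator is self-adjoint
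and bounded uniformly in $k$. Only the first entry of $D$ is positive, and
$\int M^2J_0^2\,d\xi\le1$. Hence $1-Q\ge\tau/(1+\tau)$. If
$(D-\Gamma)\Phi=0$, then $(1-Q)\M\Phi=0$, so $\M\Phi=0$ and $D\Phi=0$. Thus
$\alpha$ exists. It is bounded because $D^{-1}\Gamma\to0$ as $|k|\to\infty$.
Finally, $(1-Q)(1+P)=1$.
\end{proof}

We denote by $u_\Phi$ the drift of a field $\Phi$, and put
$u[y]=u_{\Phi[y]}$. For a solution $f$, we write $\Phi=\Phi[f]$ and $u=u[f]$.
Since $u\cdot\nabla_x\chi=0$, equation \eqref{eq:GK} is equivalent to
\begin{equation}\label{eq:f}
\cT f=-vP\p_zf+Lf,
\end{equation}
where
\begin{align*}
\cT&=\p_t+v\p_z+u\cdot\nabla_x+\omega\p_{x_2}+\nu\cA,\qquad
\cA=-\Delta_{x,\xi}+\tfrac14|\xi|^2-\tfrac32,\\
Ly&=-\bigl(\nu\cA+(\omega+\omega_*)\p_{x_2}\bigr)Py
+\nu\sum_jMc_j\int Mc_j(1+P)y\,d\xi .
\end{align*}

\section{Properties of the gyroaverage}\label{sec:gyro}

Let $j(a)$ be either $J_0(a)$ or $J_1(a)/a$. This function is smooth and even.
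For $a\ge1/4$ it equals $\sum_\pm e^{\pm ia}j_\pm(a)$, with
$|j_\pm^{(n)}(a)|\ls a^{-1/2-n}$. The first lemma is an estimate of Strichartz
type, proved by the usual $TT^*$ argument; compare \cite{GV}.

\begin{lem}\label{lem:circle}
For functions $\psi$ on $\T^2$ and for $KR\ge1$,
\begin{align}
\int_0^\infty e^{-r^2/4}\|j(|k|r)\psi\|_{L^\infty}^2\,dr
&\ls\|\psi\|_{H^{1/2}}^2,\label{eq:circ1}\\
\int_R^\infty e^{-r^2/4}\|j(|k|r)P_K\psi\|_{L^\infty}^2\,dr
&\ls K(KR)^{-1/2}\|\psi\|_{L^2}^2.\label{eq:circ2}
\end{align}
\end{lem}

\begin{proof}
We claim that, for all $R>0$,
\begin{equation}\label{eq:shell}
\int_R^{2R}\|j(|k|r)P_K\psi\|_{L^\infty}^2\,dr
\ls(1+R)^2K\min\{KR,(KR)^{-1/2}\}\|P_K\psi\|_{L^2}^2.
\end{equation}
If $KR\le1$ or $K=1$, this follows from Bernstein's inequality. Otherwise, take
$c\in C_c^\infty(1/2,4)$ equal to $1$ on $[1,2]$, and a measurable map
$r\mapsto x(r)$. Let $T$ send $\psi$ to the function
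$r\mapsto\bigl(j(|k|r)c(|k|/K)\psi\bigr)(x(r))$ on $[R,2R]$. By Poisson
summation, the kernel of $TT^*$ is $(KR)^{-1}$ times a sum of integrals
\[
\int_{\R^2}e^{i(y\cdot k+s|k|)}\tilde c(|k|/K)\,dk,\qquad s=\pm r\pm r'.
\]
Here $\tilde c$ is bounded in $C_c^\infty(1/2,4)$, and $y$ runs over the
periodic images of $x(r)-x(r')$. By stationary phase, each integral is
$O(K^2(1+K|s|)^{-1/2})$. If $|y|\ge2|s|$, it is $O(K^2(K|y|)^{-3})$. The
kernel is therefore bounded by
\[
C(1+R)^2KR^{-1}(1+K|r-r'|)^{-1/2},
\]
and Schur's test gives \eqref{eq:shell}.

Summing over dyadic shells gives \eqref{eq:circ2}. For \eqref{eq:circ1}, take
square roots in \eqref{eq:shell} and sum over $K$. It remains to note that the
matrix $\min\{(KR)^{1/2},(KR)^{-1/4}\}$, with dyadic $K$ and $R$, is bounded
on $\ell^2$.
\end{proof}

Given $K$, we separate small and large Larmor radii by
\[
\eta_1=\eta(K^{1/3}r),\qquad\eta_2=1-\eta_1,
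\]
where $\eta$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. The letter $\fp$ denotes any fixed weight of polynomial growth
in $\xi$.

\begin{lem}\label{lem:gyro}
The following estimates hold uniformly in $v$:
\begin{align}
|\fp\,\p_{x,w}^\gamma\p_v^n\M\Psi|&\ls\|\Psi\|_{H^{|\gamma|-1/2}},
\label{eq:g1}\\
|\fp\,u_\Phi\,\M\Psi|&\ls\|\Phi\|_{H^{1/2}}\|\Psi\|_{H^{1/2}},\label{eq:g2}\\
\|\ip{v}^{-1}\ip{w}^{-2}u_\Phi\|_{L^6(\T^2\times\R^2)}
&\ls\|\Phi\|_{H^{4/3}}.\label{eq:g3}
\end{align}
Moreover,
\begin{equation}\label{eq:g4}
\begin{aligned}
|\fp\,\eta_1\M P_K\Psi|&\ls K^{-2/3}\|\Psi\|_{L^2},\\
|\fp\,u_\Phi\,\eta_2\M P_K\Psi|
&\ls K^{1/3}\|\Phi\|_{H^{1/2}}\|\Psi\|_{L^2}.
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
The factor $M$ absorbs all polynomial weights, and
\[
|\p_w^\gamma j(|k||w|)|\ls|k|^{|\gamma|}(1+|k|r)^{-1/2}.
\]
Integrating the square against $r\,dr$ gives \eqref{eq:g1} and the first
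estimate in \eqref{eq:g4}. The same bound gives
$r\|\nabla j(|k|r)\Phi\|_{L^2}^2\ls\|\Phi\|_{H^{1/2}}^2$. We put $u_\Phi$ in
$L^2_x$ and the other factor in $L^\infty_x$. Then \eqref{eq:circ1} yields
\eqref{eq:g2}, and \eqref{eq:circ2} with $R=K^{-1/3}$ yields the second
estimate in \eqref{eq:g4}. Finally, \eqref{eq:g3} follows from
$H^{2/3}(\T^2)\subset L^6$, Minkowski's inequality, and
$\|j(|k||w|)\|_{L^6_w}=C|k|^{-1/3}$.
\end{proof}

By duality, $\M^*$ maps $\fh$ to $H^{1/2}$, and $\M^*u$ maps $\fh$ to
$H^{-1/2}$ with norm $O(b)$. In particular,
\begin{equation}\label{eq:basic}
b\ls\|f\|,\qquad\|Py\|_1\ls\|y\|,\qquad\|uPy\|\ls b\|y\|,\qquad
\|Ly\|\ls\|\Lambda y\|.
\end{equation}

\section{Free energy and local solutions}\label{sec:local}

Let $\p^\gamma$ denote derivatives in $(x,z)$, and put
\[
e_n^2=\sum_{|\gamma|\le n}\int\|\p^\gamma f\|^2dz,\qquad
d_n^2=\sum_{|\gamma|\le n}\int\|\p^\gamma f\|_1^2\,dz .
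\]
We split $u=u^\flat+\ip{\xi}u^\sharp$, where $u^\flat$ is the contribution of
$\phi$. By \eqref{eq:chi} and \eqref{eq:fields}, the Fourier coefficients in
$(x,z)$ satisfy, uniformly in $\xi$,
\begin{equation}\label{eq:usymbol}
|\widehat{u^\flat[y]}|\ls\ip{k}^{1/2}\|\hat y\|_{L^2_\xi},\qquad
|\widehat{u^\sharp[y]}|\ls\ip{k}^{-1/2}\|\hat y\|_{L^2_\xi}.
\end{equation}

\begin{prop}\label{prop:local}
Every $f_0\in\mathscr S$ generates a unique smooth solution on a maximal
interval $[0,T)$. A smooth solution on a bounded interval $I$ satisfies
$\cE_I(f)<\infty$. If $T<\infty$, then
$\sup_{t<T}e_2^2+\int_0^Td_2^2\,dt=\infty$.
\end{prop}

\begin{proof}
Pair \eqref{eq:f} with $(1+P)f$. The terms $v\p_z(1+P)f$ and
$u\cdot\nabla_xf$ contribute zero. By \eqref{eq:basic},
\[
\frac d{dt}\int\ip{f,(1+P)f}\,dz+\nu d_0^2\le Ce_0^2 .
\]
This is the free energy estimate, and it bounds $\cE_I(f)$.

Let $n\ge3$ and $\delta=(\sum_{|\gamma|\le2}\int\|\Lambda\p^\gamma
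f\|^2dz)^{1/2}$, so that $\delta\ls\min\{e_3,d_2\}$. Apply $\p^\gamma$,
$|\gamma|\le n$, and pair with $(1+P)\p^\gamma f$. By \eqref{eq:basic}, the
term $u\cdot\nabla_x\p^\gamma f$ contributes $O(e_2e_nd_n)$. For the
commutators we use Moser's inequalities on $\T^2\times\T$ at fixed $\xi$,
together with \eqref{eq:usymbol} and its consequence
\[
\|u^\flat\|_{L^\infty}+\|\nabla_{x,z}u^\sharp\|_{L^\infty}\ls\delta .
\]
We also have $\|\nabla_xf\|_{L^2_\xi L^\infty_{x,z}}\ls\delta$. The commutator
with $u^\flat$ is then the $x$-divergence of a function with $L^2$ norm
$O(e_2(e_nd_n)^{1/2}+\delta e_n)$. The other commutator is $\ip{\xi}$ times a
function with $L^2$ norm $O(\delta e_n)$. Hence
\begin{equation}\label{eq:tame}
\frac d{dt}\sum_{|\gamma|\le n}\int\ip{\p^\gamma f,(1+P)\p^\gamma f}\,dz
+\nu d_n^2\le C_n(1+e_2^4+\delta^2)e_n^2 .
\end{equation}

These estimates also hold after projecting the equation onto finitely many
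Fourier modes in $(x,z)$, which gives a semilinear parabolic system in $\xi$.
The Galerkin method then yields a solution for a time depending only on
$e_3(0)$, with all $e_n$ bounded. Weighted energy estimates for $\cT$ give
decay in $\xi$. Indeed, the right side of \eqref{eq:f} has a Gaussian factor,
and the linear growth of $\p^\gamma u$ is absorbed by $\nu|\xi|^2/4$.
Derivatives in $\xi$ are bounded by induction, since their commutators with
$\cT$ contain fewer $\xi$-derivatives. Thus the solution is smooth. The same
argument solves the linear equation $\cT y=q$ in $\mathscr S$.

The difference $y$ of two smooth solutions satisfies the linear equation
\eqref{eq:f} with the additional term $u[y]\cdot\nabla_xf$, which is
$O(\|\Lambda y\|)$. Pairing with $(1+P)y$ gives uniqueness. The last assertion
follows from \eqref{eq:tame} and Gronwall's inequality.
\end{proof}

Hereafter, $f$ is a smooth solution on $[0,T)$ with $T<\infty$. Constants may
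depend on $f$ and $T$. They do not depend on $K$, or on the compact interval
$I=[t_0,t_1]\subset[0,T)$ under consideration. We always assume $|I|\le1$.

\section{Elimination of the parallel force}\label{sec:transform}

For $k\ne0$ and $\lambda\in\mathbb C\setminus\R$, the dispersion matrix is
\[
\fD(\lambda)=D-\lambda\int\frac{\M^*\M}{\lambda-v}\,dv
=\alpha^{-1}-\int\frac{v\,\M^*\M}{\lambda-v}\,dv .
\]
It extends smoothly to each closed half-plane.

\begin{lem}\label{lem:penrose}
The matrix $\fD$ is invertible on both closed half-planes. Its inverse $E$ is
bounded. The boundary values $E_\pm(v)=E(v\pm i0)$ and their derivatives are
bounded uniformly in $v$ and $k\neq0$.
\end{lem}

\begin{proof}
Suppose $\fD(\lambda)\Phi=0$. If $\lambda\notin\R$, put
$y=v\M\Phi/(\lambda-v)$. Then $\Phi[y]=\Phi$ and $v(1+P)y=\lambda y$. Pairing
with $(1+P)y$ shows that $\lambda\ip{y,(1+P)y}$ is real. Hence $y=0$ and
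$\Phi=0$.

If $\lambda=0$, then $\fD=D$ is invertible. If $\lambda$ is real and nonzero,
the imaginary part of $\ip{\fD(\lambda\pm i0)\Phi,\Phi}$ is a nonzero multiple
of $|\M(\lambda)\Phi|^2$. The functions $J_0(|k|r)$ and $rJ_1(|k|r)$ are
linearly independent, so $B_\parallel=0$ and $\phi=\lambda A_\parallel$. Then
$\lambda\M(v)\Phi/(\lambda-v)=MJ_0\phi$, and the first row of $\fD\Phi=0$
reads
\[
\Bigl(1+\tau-\int M^2J_0^2\,d\xi\Bigr)\phi=0.
\]
Hence $\Phi=0$ again.

Since $\fD\to\alpha^{-1}$ at infinity, the bounds hold for each $k$. They are
uniform for large $k$, because $\alpha$ is bounded while $\fD-\alpha^{-1}$ and
its derivatives are $O(|k|^{-1})$.
\end{proof}

We set $E=0$ for $k=0$. Let
\[
Hn(v)=\mathrm{p.v.}\int\frac{n(v')}{v-v'}\,dv',\qquad H_+=H-i\pi .
\]
These operators are bounded on $L^p(\R)$, $1<p<\infty$, for functions with
values in a Hilbert space. Moreover $[v,H]n=[v,H_+]n=\int n\,dv$. We define
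\[
\cK=v\,\M E_+H_+\M^*,\qquad \sigma[y]=\int\ip{v}^{-2}|y|\,dv .
\]

\begin{lem}\label{lem:K}
We have $[v,\cK]-\cK vP=vP$. If $Y=(1+\cK)y$, then
\begin{equation}\label{eq:inverse}
y=Y-v\,\M H_+E_-\M^*Y,\qquad\Phi[y]=\int E_-\M^*Y\,dv .
\end{equation}
Consequently $\|\Phi[y]\|_{H^{1/2}}\ls\sigma[Y]$. Furthermore, $1+\cK$ is an
isomorphism for the norms $\|\cdot\|_{\pm1}$ and $\|\cdot\|_{L^p_v}$,
$1<p<\infty$.
\end{lem}

\begin{proof}
The first identity is the computation
\[
([v,\cK]-\cK vP)y=v\M E_+\bigl(\alpha^{-1}-H_+(v\M^*\M)\bigr)\Phi[y]
=v\M\Phi[y].
\]
Next, let $y$ be smooth and $N(\lambda)=\int(\lambda-v)^{-1}\M^*y\,dv$. By the
Plemelj formulas, the jump of $EN$ across the real axis is
\[
E_-(N_+-N_-)+E_-(\fD_--\fD_+)E_+N_+=-2\pi i\,E_-\M^*Y .
\]
Since $EN$ vanishes at infinity, Liouville's theorem gives
\[
E(\lambda)N(\lambda)=\int\frac{E_-\M^*Y}{\lambda-v}\,dv .
\]
Letting $\lambda\to v+i0$ gives the first formula in \eqref{eq:inverse}.
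Multiplying by $\lambda$ and letting $\lambda\to i\infty$ gives the second.
The bounds for $\cK$, for the operator in \eqref{eq:inverse}, and for their
adjoints follow from \eqref{eq:g1}, because $H_+$ commutes with $\p_v$.
\end{proof}

\begin{defi}
We say that $F=(F',F'')$ represents $q$ if
$q=\dv_{x,\xi}F'+\ip{\xi}F''$.
\end{defi}

Any $q$ has a representative with $\|F\|\ls\|q\|_{-1}$, and every
representative satisfies $\|q\|_{-1}\ls\|F\|$. Put
$\cR=[\omega\p_{x_2}+\nu\cA,\cK]+\cK L$ and $\cK_K=P_K\cK$. By \eqref{eq:f}
and Lemma~\ref{lem:K},
\begin{equation}\label{eq:TK}
\cT\cK_Kf=vP\p_zP_Kf+[u\cdot\nabla_x,\cK_K]f+P_K\cR f .
\end{equation}
Therefore $G=(1+\cK)f$ satisfies $b\ls\sigma[G]$ and solves
\begin{equation}\label{eq:G}
\cT G=[u\cdot\nabla_x,\cK]f+(\cR+L)f .
\end{equation}
No derivative in $z$ remains on the right side.

\begin{lem}\label{lem:comm}
Let $1<p<\infty$.
\begin{enumerate}
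\item $[u\cdot\nabla_x,\cK]y=\dv_x([u,\cK]y)$, and
$\|\fp\,[u,\cK]y\|_{L^p_v}\ls b\|y\|_{L^p_v}$. The same holds for $\cK_K$. In
addition, $\|[u\cdot\nabla_x,\cK_K]y\|\ls Kb\|y\|$.
\item $\|\cR y\|\ls\|y\|_1$, and $(\cR+L)y$ has a representative with
$\|\fp F\|_{L^p_v}\ls\|y\|_{L^p_v}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:g1} and \eqref{eq:g2}, the operator $u\cK$ factors through
$L^p(\R;H^{1/2})$, and $\cK u$ factors through $L^p(\R;H^{-1/2})$. Both have
norm $O(b)$. The drift is divergence free, and $\nabla_x$ commutes with $\cK$.
In each term of $[u\cdot\nabla_x,\cK_K]$, the derivative can be placed next to
$P_K$. This proves (1).

The commutators $\cK'=[\p_v,\cK]$ and $\cK''=[\p_v,\cK']$ are obtained by
differentiating the coefficients of $\cK$, so they obey the same bounds as
$\cK$. We have
\[
[\p_v^2,\cK]=2\p_v\cK'-\cK''=2\cK'\p_v+\cK''.
\]
By \eqref{eq:g1}, every other term of $\cR$ or $L$ has the form $\Lambda B$,
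where $B$ commutes with $\Lambda$ and $\fp B$ is bounded on $L^p(\R;\fh)$.
Since $\Lambda=\Lambda^{-1}-\dv_x\nabla_x\Lambda^{-1}$, this proves (2).
\end{proof}

\section{Properties of the Kolmogorov equation}\label{sec:kolm}

Let $\cL=\p_t+v\p_z-\nu\p_v^2$. The drift disappears when we take norms in
$\fh$. Indeed, $\cT y=q$ implies
\begin{equation}\label{eq:env}
\cL|y|^2+2\nu\bigl(|\nabla_{x,\xi}y|^2+\tfrac14|\xi y|^2\bigr)
=3\nu|y|^2+2\operatorname{Re}\ip{q,y}_\fh .
\end{equation}
We record two consequences of the chain rule. First, applying it to
$(|y|^2+\epsilon)^{1/2}$ and letting $\epsilon\to0$, we get
\begin{equation}\label{eq:env1}
\cL|y|\le C|y|+|q| .
\end{equation}
Second, suppose $F$ represents $q$, and $p=2$ or $p\ge4$. Integrating by parts
in $(x,w)$ and using Young's inequality, we get
\begin{equation}\label{eq:envp}
\cL|y|^p+c|y|^{p-2}\bigl(|\nabla_{x,\xi}y|^2+|\xi y|^2\bigr)
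\le C|y|^p+C|y|^{p-2}|F|^2+\p_vS',
\end{equation}
where $S'=p|y|^{p-2}\operatorname{Re}\ip{F'_v,y}_\fh$.

\begin{defi}
A function $U(t,z,v)\ge0$ has mass at most $\fm$ on $I$ if
\[
\cL U\le CU+S+\p_vS',\qquad S\ge0,\qquad (S')^2\le US,
\]
and $\iint U(t_0)\,dzdv+\int_I\iint S\,dzdvdt\le\fm$.
\end{defi}

All such $U$ below decay rapidly in $v$. Since $|I|\le1$, the term $CU$ is
removed by an exponential factor, and we ignore it in the proofs. For
$0<t\le1$, the transition density of the Kolmogorov process from $(z',v')$ to
$(z,v)$ is bounded \cite{Kol} by
\begin{equation}\label{eq:kernel}
Ct^{-2}\exp\Bigl(-c\frac{\dist(z,z'+tv')^2}{t^3}-c\frac{(v-v')^2}{t}\Bigr).
\end{equation}
In particular, the density of $Z_t$ has $L^2$ norm $O(t^{-3/4})$, and so
\begin{equation}\label{eq:kL2}
\fk_I(a)\ls|I|^{1/4}\|a\|_{L^\infty_tL^2_z}.
\end{equation}

\begin{lem}\label{lem:dual}
Suppose $U$ has mass at most $\fm$, and let $\rho=\int U\,dv$. For continuous
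$a(t,z)\ge0$,
\[
\int_I\!\int a\rho\,dzdt\ls\fk_I(a)\,\fm,\qquad
\|\rho\|_{L^1_tL^2_z}\ls|I|^{1/4}\fm,\qquad
\|\rho\|_{L^\infty_tL^1_z}\ls\fm .
\]
\end{lem}

\begin{proof}
We may assume that $a$ is smooth and $\fk=\fk_I(a)>0$. Let $\psi$ solve
$\cL^*\psi=a$ with $\psi(t_1)=0$, so that $0\le\psi\le\fk$. The function
$\tilde\psi=2\psi-\psi^2/(2\fk)$ satisfies
\[
0\le\tilde\psi\le2\fk,\qquad|\p_v\tilde\psi|\le2|\p_v\psi|,\qquad
\cL^*\tilde\psi\ge a+\nu(\p_v\psi)^2/\fk .
\]
Using it as a test function, we obtain
\[
\int aU+\frac\nu\fk\int(\p_v\psi)^2U
\le2\fk\fm+2\int|\p_v\psi|(US)^{1/2}.
\]
Young's inequality gives the first bound. The second follows by duality from
\eqref{eq:kL2}, and the third by integrating the inequality for $U$.
\end{proof}

The next lemma is the crossing estimate.

\begin{lem}\label{lem:cross}
Suppose $U=|y|^2$ has mass at most $\fm$, with $S'=0$. Then, for $1\le s<2$,
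there is $\kappa>0$ such that
\[
[\sigma[y]]_{s,I}\le C_s|I|^\kappa\,\fm^{1/2}.
\]
\end{lem}

\begin{proof}
Fix $1<a\le2$ and put $\zeta(v)=\min\{|v|,1\}^a$.

\noindent\underline{\textit{Step 1}}. We show that, for all $z$ and $v\ne0$,
\begin{equation}\label{eq:line}
\int_0^1t^{-3/2}e^{-c\dist(z+tv,0)^2/t^3}\,dt\ls1+|v|^{-1}.
\end{equation}
Let $l$ be the period of $\T$ and $d=\dist(z,0)$. For dyadic $\mu\le1$, let
$I_\mu$ be the integral over $[\mu/2,\mu]$. On this interval $z+tv$ covers
$O(1+|v|\mu)$ periods, and each contributes $O(|v|^{-1})$. Hence
$I_\mu\ls\mu+|v|^{-1}$. The terms with $|v|\mu>l/4$ therefore sum to $O(1)$.
At most four terms have $|v|\mu\in[d/2,4d]$. For all other terms,
$\dist(z+tv,0)\ge|v|\mu/4$, so that
$I_\mu\ls\mu^{-1/2}e^{-c'v^2/\mu}$. These sum to $O(|v|^{-1})$.

\noindent\underline{\textit{Step 2}}. Fix a Kolmogorov process started at a
time $t'\in I$, and let
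\[
Q(t)=\int\zeta(v-V_t)\,U(t,Z_t,v)\,dv .
\]
We claim that $\E\int_{t'}^{t_1}Q\,dt\ls\fm$. By Duhamel's formula, it suffices
to bound this quantity by a constant when $U$ is the density of a second,
independent process started from a point. Condition on both states at the
later of the two starting times, and call their difference $(z,v)$. The
difference evolves as a Kolmogorov process with $2\nu$ in place of $\nu$. By
\eqref{eq:kernel}, the expectation is at most
\[
C\int_0^1\bigl(\zeta(v)+t^{a/2}\bigr)t^{-3/2}
e^{-c\dist(z+tv,0)^2/t^3}\,dt .
\]
This is bounded, by \eqref{eq:line} and $a>1$.

\noindent\underline{\textit{Step 3}}. Evaluate $\sigma=\sigma[y]$ and $\rho$
at $(t,Z_t)$. Splitting the integral at $|v-V_t|=\lambda\le1$, we find
\[
\sigma\ls\lambda^{1/2}\rho^{1/2}+\lambda^{(1-a)/2}Q^{1/2}.
\]
The choice $\lambda=(Q/\rho)^{1/a}$ gives $\sigma^2\ls Q^{1/a}\rho^{1-1/a}$. By
\eqref{eq:kL2}, $\fk_I(\rho^{1/2})\ls\fm^{1/2}$. H\"older's inequality now
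gives $[\sigma]_{s',I}\ls\fm^{1/2}$ for $s'=2a/(2a-1)$. Choose $a$ so that
$s'>s$, and use $[\sigma]_{s,I}\le|I|^{1/s-1/s'}[\sigma]_{s',I}$.
\end{proof}

A more regular source gives an exponent larger than $2$.

\begin{lem}\label{lem:disp}
Let $\cT y=q$ on $I$, let $9/5<p\le2$, and let $I'$ be the second half of $I$.
Then
\[
[\sigma[y]]_{3,I'}\ls|I|^{-3/4}\|y(t_0)\|_{L^2_z}+\|q\|_{L^2_tL^p_z}.
\]
\end{lem}

\begin{proof}
The integral of \eqref{eq:kernel} against $\ip{v}^{-2}dv$ has
$L^{p'}_{z'}$ norm $O(\ip{v'}^{-2}t^{-3/(2p)})$. By \eqref{eq:env1},
Duhamel's formula and Minkowski's inequality,
\[
\|\sigma[y](t)\|_{L^\infty_z}\ls(t-t_0)^{-3/4}\|y(t_0)\|_{L^2_z}
+\int_{t_0}^t(t-t')^{-3/(2p)}\|q(t')\|_{L^p_z}\,dt'.
\]
Since $t^{-3/(2p)}\in L^{6/5}(0,1)$, convolution with it maps $L^2$ to $L^3$.
Finally, $[\sigma]_{3,I'}\le\|\sigma\|_{L^3(I';L^\infty_z)}$.
\end{proof}

\section{Velocity averaging for the gyrokinetic equation}\label{sec:avg}

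In this section and the next, we fix
\[
\theta=\frac1{30},\qquad s=2-\theta,\qquad\frac1p=\frac12+\frac\theta4,
\]
and we work on $I$ with the norm
\[
\cN(y)=\cE_I(y)+\|y\|_{L^2_tL^4_z}+\|b^{s/2}y\|_{L^2_{t,z}} .
\]
The free energy bounds $b$ in $L^\infty_tL^2_z$. Since $b=b^{\theta/2}b^{s/2}$
and $1/p'=(1-\theta)/2+\theta/4$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\|by\|_{L^2_tL^p_z}\ls\cN(y),\qquad
K\|P_Ky\|_{L^2_tL^{p'}_z}\ls K^\theta\cN(y).
\end{equation}
For a function of $(t,x,z)$, let $\|\Psi\|_*$ be the $L^2$ norm of
$|\p_z|^{1/2}\Psi$ on $I\times\T^2\times\T$. We define
\[
X_K(y)=\sup_\vartheta\Bigl\|\int\vartheta(v)P_K\M^*y\,dv\Bigr\|_*,
\]
where the supremum is over real $\vartheta$ with
$\|\ip{v}^{-2}\vartheta\|_{H^1(\R)}\le1$. Up to constant factors, this
includes $\vartheta=1$ and $\vartheta=v$. The proof below uses the commutator
approach to averaging lemmas \cite{AL,JLT}.

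\begin{lem}\label{lem:avg}
Let $y$ be a real smooth solution of $\cT y=-v\M\p_z\Psi+q$ on $I$. Then
\[
X_K(y)\ls K^{-1/15}\bigl(\cN(y)+\|q\|_{L^2_{t,z}}\bigr)
+K^{-1}\|P_K\Psi\|_* .
\]
\end{lem}

\begin{proof}
For $i=1,2$, let $X^i$ be defined as $X_K(y)$, with $\eta_i\M$ in place of
$\M$. These numbers are finite, and $X_K(y)\le X^1+X^2$. Fix $i$ and
$\vartheta$, and put
\[
B(v)=\vartheta(v)\,\eta_i\M(v)P_K,\qquad n=B^*y .
\]
By Lemma~\ref{lem:gyro}, the operator norms from $L^2(\T^2)^3$ to $\fh$ satisfy
\begin{equation}\label{eq:gain}
\sup_v\|B\|_{\rm op}\ \sup_v\|uB\|_{\rm op}\ls bK^{-1/6}.
\end{equation}
Indeed, the two factors are $K^{-2/3}$ and $bK^{1/2}$ for $i=1$, and they are
$K^{-1/2}$ and $bK^{1/3}$ for $i=2$. Without the splitting, there would be no
gain.

Let $\Sigma=\p_z|\p_z|^{-1}$, set to zero on constants. Both $\Sigma$ and $H$
are skew-adjoint, $\p_z\Sigma=-|\p_z|$, and $[v,H]n=\int n\,dv$. With inner
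products over all variables except time, it follows that
\begin{equation}\label{eq:commid}
\Bigl\|\int n\,dv\Bigr\|_*^2
=-\bigl[\ip{\Sigma Hn,n}\bigr]_{t_0}^{t_1}
+2\int_I\ip{\psi,(\p_t+v\p_z)y}\,dt,\qquad\psi=B\Sigma Hn .
\end{equation}
The boundary terms are $O(K^{-1}\cE_I(y)^2)$. We substitute the equation and
estimate three groups of terms.

\noindent\underline{\textit{The drift}}. We have
$\ip{\psi,u\cdot\nabla_xy}=-\ip{u\cdot\nabla_x\psi,y}$ and
$\psi=BHB^*\Sigma P_Ky$. By \eqref{eq:gain}, the contribution is at most
\[
CK^{-1/6}\int_I\!\int b\|y\|\,K\|\Sigma P_Ky\|\,dzdt
\ls K^{\theta-1/6}\cN(y)^2=K^{-2/15}\cN(y)^2 .
\]
Here we used \eqref{eq:holder} and the boundedness of $\Sigma$ on $L^{p'}_z$.

\noindent\underline{\textit{The terms $\nu\cA y$, $\omega\p_{x_2}y$ and $q$}}.
Multiplication by an $H^1(\R)$ function is bounded on $H^1(\R)$. Hence
\eqref{eq:g1} gives
\[
\|\fp\psi\|\ls K^{-1}\|\Sigma P_Ky\|,\qquad
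\|\psi\|_1\ls K^{-1}\|\Sigma P_Ky\|_1 .
\]
These terms therefore contribute
$O\bigl(K^{-1}(\cE_I(y)^2+\|q\|_{L^2_{t,z}}^2)\bigr)$.

\noindent\underline{\textit{The parallel force}}. We can write
\[
vB^*\M=\sum_{j=1}^3\vartheta(v)\,v^je^{-v^2/2}\,\Gamma_jP_K,
\]
with matrix multipliers $\Gamma_j$ of norm $O(K^{-1})$ which do not depend on
$v$. Moving $H$ onto the scalar coefficient, we obtain a velocity average of
$P_K(\eta_i\M)^*y$ with the weight
$\tilde\vartheta=\vartheta\,H(\vartheta v^je^{-v^2/2})$. This weight satisfies
$\|\ip{v}^{-2}\tilde\vartheta\|_{H^1}\ls1$. We put half of the derivative
$\p_z$ on each factor. The contribution is $O(K^{-1}X^i\|P_K\Psi\|_*)$.

Taking the supremum over $\vartheta$ in \eqref{eq:commid} and using Young's
inequality proves the lemma.
\end{proof}

\section{Integrability of the fields via velocity averaging}\label{sec:field}

We keep the drift $u$ of the solution fixed, and solve on $I$ the linear
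problems
\begin{align*}
\cT G_0&=Lf,&G_0(t_0)&=f(t_0),\\
\cT f_K&=-v\M\p_zP_K\Phi,&f_K(t_0)&=0 .
\end{align*}
Put $G_K=f_K+\cK_Kf$ for dyadic $K\ge1$. By linearity, $f=G_0+\sum_Kf_K$ and
$G=G_0+\sum_KG_K$. By \eqref{eq:TK},
\[
\cT G_K=q_K:=[u\cdot\nabla_x,\cK_K]f+P_K\cR f .
\]
Let $q_0=Lf$, and for $K=0,1,2,4,\dots$ let
\[
\fm_K=\|G_K(t_0)\|_{L^2_z}^2+2\int_I\iint|\ip{q_K,G_K}_\fh|\,dzdvdt .
\]
By \eqref{eq:env}, $|G_K|^2$ has mass at most $\fm_K$ with $S'=0$, and
$\cE_I(G_K)^2\ls\fm_K$. The free energy bound gives $\fm_0\ls1$.

\begin{lem}\label{lem:pieces}
If $\fk_I(b^s)\le1$, then $\fm_K^{1/2}\ls K^{-1/50}\cN(f)$ for all $K\ge1$.
\end{lem}

\begin{proof}
Write $N=\cN(f)$, which we may assume positive, and $\mu=\fm_K^{1/2}/N$. By
Lemma~\ref{lem:dual}, $\cN(G_K)\ls\mu N$. Taking a geometric mean of the two
bounds in Lemma~\ref{lem:comm}(1), we get
\[
\int|\ip{q_K,G_K}_\fh|\,dv\ls
K^\theta b\|f\|\,\|G_K\|_1^{1-\theta}\|G_K\|^\theta+\|f\|_1\|G_K\| .
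\]
By \eqref{eq:g1}, $\cN(\cK_Kf)\ls K^{-1}N$. Hence H\"older's inequality and
\eqref{eq:holder} give
\begin{equation}\label{eq:mK}
\fm_K\ls K^{-2}N^2+K^\theta N\,\cE_I(G_K)^{1-\theta}(\mu N)^\theta .
\end{equation}
For bounded $K$, this implies $\mu^2\ls1+\mu$, which suffices.

Now let $K$ be large. We first apply Lemma~\ref{lem:avg} to $f$, with
$\Psi=\Phi$ and $q=Lf$. Since $\|P_K\Phi\|_*\ls X_K(f)$, the last term in that
lemma is absorbed, and
\[
\|P_K\Phi\|_*\ls K^{-1/15}N .
\]
We next apply it to $f_K$. Together with the energy estimate for $f_K$, this
yields
\[
\cE_I(f_K)^2\ls\|P_K\Phi\|_*\,X_K(f_K)
\ls K^{-2/15}N\cN(f_K)+K^{-1}N^2 .
\]
Therefore $\cE_I(G_K)^2\ls(K^{-2/15}\mu+K^{-1})N^2$. If $\mu\le K^{-1/2}$,
there is nothing to prove. Otherwise \eqref{eq:mK} gives
\[
\mu^2\ls K^\theta\mu^\theta\bigl(K^{-2/15}\mu\bigr)^{(1-\theta)/2},
\]
that is, $\mu^{89/60}\ls K^{-7/225}$. Since
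$\frac{7}{225}\cdot\frac{60}{89}>\frac1{50}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
\underline{\textit{Step 1}}. Suppose $\fk_I(b^s)\le\epsilon\le1$. We have
$\|f\|\ls\|G\|\le\sum_{K\ge0}\|G_K\|$. Lemmas~\ref{lem:dual}
and~\ref{lem:pieces} give
\[
\cN(f)\ls1+(\epsilon^{1/2}+|I|^{1/8})\sum_{K\ge0}\fm_K^{1/2}
\ls1+(\epsilon^{1/2}+|I|^{1/8})\,\cN(f).
\]
Fix a small $\epsilon$. For $|I|$ small, we obtain
\begin{equation}\label{eq:closed}
\cN(f)\ls1,\qquad\fm_K^{1/2}\ls\ip{K}^{-1/50}.
\end{equation}
Since $b\ls\sum_{K\ge0}\sigma[G_K]$, Lemma~\ref{lem:cross} then gives
$[b]_{s,I}\ls|I|^\kappa$.

Hence there is $0<\ell\le\min\{1,T/2\}$, independent of $t_0$, with the
following property: if $|I|\le\ell$ and $\fk_I(b^s)\le\epsilon$, then
\eqref{eq:closed} holds and $\fk_I(b^s)\le\epsilon/2$. The function $b$ is
bounded on compact subintervals of $[0,T)$. So $\fk_I(b^s)$ is continuous in
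$t_1$, and it vanishes at $t_1=t_0$. By continuity, \eqref{eq:closed} holds
whenever $|I|\le\ell$.

\noindent\underline{\textit{Step 2}}. Let $|I|=\ell$, and let $I'$ be its
second half. By Lemma~\ref{lem:comm}, \eqref{eq:holder} and
\eqref{eq:closed}, we have $\|q_K\|_{L^2_tL^p_z}\ls\ip{K}$. Here
$p=120/61>9/5$. Lemmas~\ref{lem:disp} and~\ref{lem:cross} give, for every
$s'<2$,
\[
[\sigma[G_K]]_{3,I'}\ls\ip{K},\qquad
[\sigma[G_K]]_{s',I'}\le C_{s'}\ip{K}^{-1/50}.
\]
Let $\lambda=1/200$. Choose $s'$ so close to $2$ that
\[
\frac1{s_1}:=\frac{1-\lambda}{s'}+\frac\lambda3<\frac12 .
\]
By H\"older's inequality, $[\sigma[G_K]]_{s_1,I'}\ls\ip{K}^{-1/100}$. Summing
over dyadic $K$ gives $[b]_{s_1,I'}\ls1$.

Every compact $J\subset[0,T)$ of length at most $\ell/2$ lies either in such an
$I'$, or in $[0,\ell]$, where $b$ is bounded.
\end{proof}

\section{Regularity of the distribution function}\label{sec:reg}

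The exponent $p$ is now arbitrary again. Since $s_1>2$, Lemma~\ref{lem:main}
implies that
\begin{equation}\label{eq:small}
\fk_J(1+b^2)\ls|J|^{1-2/s_1}
\end{equation}
for all short compact intervals $J\subset[0,T)$.

\begin{lem}\label{lem:Lp}
For $4\le p<\infty$, we have $\sup_{t<T}\|G(t)\|_{L^p_{z,v}}<\infty$.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:K} and~\ref{lem:comm}, the right side of \eqref{eq:G} has a
representative with
\begin{equation}\label{eq:F}
\|\fp F\|_{L^p_v}\ls(1+b)\|G\|_{L^p_v}.
\end{equation}
By \eqref{eq:envp}, $U=|G|^p$ has mass at most
\[
\fm=\iint U(t_0)\,dzdv+C\int_J\iint(1+b^2)U\,dzdvdt
\]
on $J=[t_0,t_1]$. By Lemma~\ref{lem:dual} and \eqref{eq:small}, the last term is
at most $\fm/2$ if $|J|$ is below a fixed length. Then
$\sup_J\iint U\ls\iint U(t_0)$. Finitely many steps reach any $t<T$, with a
bound on their number independent of $t$.
\end{proof}

We next improve the integrability in the perpendicular variables. Put
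\[
\cG(t,z)=1+\|f\|+\|\ip{v}\ip{w}^2f\|_{L^2_vL^3_{x,w}} .
\]

\begin{lem}\label{lem:L3}
For $4\le p<\infty$, we have $\sup_{t<T}\|\cG(t)\|_{L^p_z}<\infty$.
\end{lem}

\begin{proof}
Let $\fp=\ip{v}^2\ip{w}^2$. We use \eqref{eq:F} with exponent $2p$ and weight
$\ip{v}\fp$, and we note that $b\ls\|G\|_{L^{2p}_v}$. By Lemma~\ref{lem:Lp},
$\|\fp F\|_{L^p_{z,v}}$ is bounded on $[0,T)$.

\noindent\underline{\textit{Step 1}}. If $\cT y=0$ on $[t-\mu,t]$, then
\begin{equation}\label{eq:nash}
\|\fp y(t)\|_{L^p_{z,v}(L^2\cap L^3)}
\ls\mu^{-1/3}\|\fp y(t-\mu)\|_{L^p_{z,v}},
\end{equation}
where the inner norm is taken in $(x,w)$. To see this, use the Feynman--Kac
formula for $\cT$ and condition on the path of $(z,v)$, which does not depend
on the other variables. Along a fixed path, we obtain a heat equation on
$\T^2\times\R^2$ with a divergence free drift and an absorption coefficient
bounded below. The weight $\ip{w}^2$ adds only bounded lower order terms.
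Nash's argument \cite{Nash} bounds this evolution from $L^2$ to $L^3$ by
$C\mu^{-2(1/2-1/3)}$, and on $L^2$ by $C$, independently of the divergence free
drift. It remains to average over paths. By \eqref{eq:kernel}, the Kolmogorov
semigroup is bounded on $L^p(\ip{v}^{2p}dzdv)$ for bounded times. This gives
\eqref{eq:nash}.

\noindent\underline{\textit{Step 2}}. Fix $t\in[T/2,T)$ and let $\mu=2^{-j}t$,
$j\ge1$. Let $y_j$ solve \eqref{eq:G} with zero data and with the source
restricted to $[t-2\mu,t-\mu]$. On this interval, $\fp y_j$ satisfies
\eqref{eq:envp} with $\fp F$ in place of $F$, because the logarithmic
derivatives of $\fp$ are bounded. Thus $Y=\|\fp y_j\|_{L^p_{z,v}}$ obeys
\[
\frac d{dt}Y^p\ls Y^p+Y^{p-2},
\]
and $Y(t-\mu)\ls\mu^{1/2}$. By \eqref{eq:nash},
$\|\fp y_j(t)\|_{L^p_{z,v}(L^2\cap L^3)}\ls\mu^{1/6}$, which is summable in
$j$. The contribution of $G(0)$ is also bounded by \eqref{eq:nash}. Hence
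$\fp G(t)$ is bounded in $L^p_{z,v}(L^2\cap L^3)$.

Finally, $f=G-\cK f$. By \eqref{eq:g1} and the embedding
$H^1(\T^2\times\R^2)\subset L^3$, we have
$\|\fp\cK f\|_{L^2_vL^3_{x,w}}\ls\|f\|\ls\|G\|$. H\"older's inequality in $v$
completes the proof.
\end{proof}

This bound controls the linearized equation.

\begin{lem}\label{lem:lin}
There is $\ell_1>0$ such that the following holds on every
$J=[t_0,t_1]\subset[0,T)$ with $|J|\le\ell_1$. If $y$ is smooth and
\[
\cT y=-vP\p_zy+Ly-u[y]\cdot\nabla_xf+q,
\]
then
\[
\cE_J(y)^2\ls\|y(t_0)\|_{L^2_z}^2+\int_J\!\int\|q\|_{-1}^2\,dzdt .
\]
\end{lem}

\begin{proof}
As in \eqref{eq:G}, $Y=(1+\cK)y$ solves $\cT Y=\tilde q$, where
\[
\tilde q=[u\cdot\nabla_x,\cK]y+(\cR+L)y+(1+\cK)\bigl(q-\dv_x(u[y]f)\bigr).
\]
By \eqref{eq:g3} and H\"older's inequality,
\[
\|u[y]f\|\ls\cG\,\|\Phi[y]\|_{H^{4/3}}\ls\cG\,\|\Lambda^{5/6}y\| .
\]
Since $b\ls\cG$, Lemmas~\ref{lem:K} and~\ref{lem:comm} give, for every
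$\epsilon>0$,
\[
\|\tilde q\|_{-1}^2\le\epsilon\|Y\|_1^2+C_\epsilon\cG^{12}\|Y\|^2
+C\|q\|_{-1}^2 .
\]
By \eqref{eq:envp} with $p=2$, the function $|Y|^2$ has mass at most
\[
\fm=\|Y(t_0)\|_{L^2_z}^2+C\int_J\!\int\|\tilde q\|_{-1}^2\,dzdt,
\]
and $\cE_J(Y)^2\ls\fm$. By \eqref{eq:kL2} and Lemma~\ref{lem:L3} with $p=24$,
we have $\fk_J(\cG^{12})\ls|J|^{1/4}$. Lemma~\ref{lem:dual} now yields
\[
\fm\le\|Y(t_0)\|_{L^2_z}^2+\bigl(C\epsilon+C_\epsilon|J|^{1/4}\bigr)\fm
+C\int_J\!\int\|q\|_{-1}^2\,dzdt .
\]
We choose $\epsilon$ and then $\ell_1$ small, and return to $y$ by
Lemma~\ref{lem:K}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Suppose the maximal time $T$ in Proposition~\ref{prop:local} is finite. Let
$\p,\p'$ be first derivatives in $(x,z)$. Lemma~\ref{lem:lin} applies to
$y=\p f$ with $q=0$. Hence
\begin{equation}\label{eq:e1}
\sup_{t<T}e_1^2+\int_0^Td_1^2\,dt<\infty .
\end{equation}
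It also applies to $y=\p\p'f$, with
\[
q=-u[\p f]\cdot\nabla_x\p'f-u[\p'f]\cdot\nabla_x\p f .
\]
On $\T^2\times\T$ we have the Sobolev inequalities
\[
\|\psi\|_{L^4}\ls\|\Lambda^{1/2}\ip{\p_z}^{1/4}\psi\|_{L^2},\qquad
\|\psi\|_{L^4}\ls\|\psi\|_{L^2}^{1/4}\|\psi\|_{H^1}^{3/4}.
\]
By the first one and \eqref{eq:usymbol}, uniformly in $\xi$,
\[
\|u^\flat[\p f]\|_{L^4}\ls d_1^{3/4}d_2^{1/4},\qquad
\|u^\sharp[\p f]\|_{L^4}\ls e_1^{3/4}e_2^{1/4}.
\]
We write the terms of $q$ containing $u^\flat$ as divergences, and apply the
second inequality to the remaining factors. Using \eqref{eq:e1}, we get
\[
\int\|q\|_{-1}^2\,dz\ls
d_1^{3/2}d_2^{1/2}e_2^{3/2}+d_1^{1/2}d_2^{3/2}e_2^{1/2}.
\]
Let $\mathcal W=\sup_Je_2^2+\int_Jd_2^2\,dt$ and $\epsilon=\int_Jd_1^2\,dt$.
Lemma~\ref{lem:lin} and H\"older's inequality give
\[
\mathcal W\ls1+e_2(t_0)^2+(\epsilon^{3/4}+\epsilon^{1/4})\,\mathcal W .
\]
By \eqref{eq:e1}, $\epsilon$ is uniformly small on short intervals, so the last
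term is absorbed. After finitely many steps we obtain
$\sup_{t<T}e_2^2+\int_0^Td_2^2\,dt<\infty$. This contradicts
Proposition~\ref{prop:local}.
\end{proof}

\begin{rmk}
Deleting $A_\parallel$ and $B_\parallel$ throughout proves the same theorem for
the electrostatic equation. The argument does not cover $\nu=0$, or
coefficients which vary along the magnetic field. Nor does it cover the
nonlinear parallel acceleration retained in \cite{GHN}, which is of higher
order in the expansion leading to \eqref{eq:GK}. For several kinetic species
with different velocity diffusivities, $[\cA,\cK]$ is of second order in $v$,
and Lemma~\ref{lem:comm}(2) fails. We leave these cases open.
\end{rmk}

\end{document}
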